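# Polynomial fluctuations for directed polymers and first-passage percolation in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the log-partition function of the directed polymer on $\mathbb Z^d$ has variance at least $n^{c/d}$ throughout the strong disorder phase, for every $d\ge1$, with a universal constant $c>0$. For $d=2$ this covers every fixed $\beta>0$. The same argument gives $\operatorname{Var}T(0,x)\ge |x|_\infty^{c/d}$ for first-passage percolation on $\mathbb Z^d$ with nonatomic integrable weights, in every direction and every dimension $d\ge2$. We also prove anti-concentration on a polynomial scale. No curvature assumption is used.

## 1. Introduction

### Results

**Directed polymers.** Let $\omega(t,x)$, $t\ge1$, $x\in\mathbb Z^d$, be i.i.d. and non-constant, with $\lambda(\beta)=\log\mathbb E e^{\beta\omega(t,x)}<\infty$ for all real $\beta$. Fix $\beta>0$, put $\xi=e^{\beta\omega-\lambda(\beta)}$, and let $S$ be simple random walk from $0$. Set
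$$W_n=E\Big[\prod_{t=1}^n\xi(t,S_t)\Big],\qquad F=F(\beta)=\lim_n \tfrac1n\,\mathbb E\log W_n .$$

**Theorem 1.** There are a universal constant $c>0$ and constants $p(d)>0$, $\chi(d,\varepsilon)>0$ with the following property. Let $d\ge1$, suppose $F(\beta)<0$, and put $h=\log W_n$. For every $\varepsilon>0$ and all sufficiently large $n$,
$$\inf_{a\in\mathbb R}\mathbb P\big(|h-a|>n^{c/d}\big)\ge p(d),\qquad \operatorname{Var}h\ge n^{c/d},\tag{1}$$
$$\sup_{a\in\mathbb R}\mathbb P\big(|h-a|\le n^{\chi(d,\varepsilon)}\big)\le\varepsilon .\tag{2}$$

The hypothesis $F(\beta)<0$ holds for all $\beta>0$ when $d=1$ [CV] or $d=2$ [L]. For $d\ge3$ it is equivalent to strong disorder, that is, to $W_n\to0$ almost surely [JL1, JL2]. So the hypothesis is sharp: either $\log W_n$ converges almost surely to a finite limit, or its fluctuations grow at least as a power of $n$.

**First-passage percolation (FPP).** Give the edges of $\mathbb Z^d$ i.i.d. nonnegative weights. Let $T(0,x)$ be the infimum of the total weights of lattice paths from $0$ to $x$.

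**Theorem 2.** Let $d\ge2$ and suppose the weight distribution is nonatomic with finite mean. Then (1) and (2) hold for $h=T(0,x)$ whenever $n=|x|_\infty$ is sufficiently large.

### Previous results

For the two-dimensional polymer at the vanishing coupling $\beta_n=\hat\beta\sqrt{\pi/\log n}$ with $\hat\beta<1$, Caravenna, Sun and Zygouras [CSZ] proved that $\log W_n$ has Gaussian fluctuations of order one. Cosco and Donadini [CD] gave a short proof by separating time scales, which is the starting point of this work. At the critical coupling, Gu and Tsai [GT] found $\sqrt{\log\log}$ fluctuations for the Stochastic Heat Flow, and the critical KPZ process was constructed in [B+]. These works do not treat fixed $\beta$, where strong-coupling KPZ behaviour is expected.

To my knowledge, the best earlier lower bounds in the setting of Theorems 1 and 2 were the following.

* **Polymers, $d=1$.** For general environments, the variance is at least of order $\log n$ [P, BC]. The true order $n^{2/3}$ is known for solvable models such as the log-gamma polymer [S].
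* **FPP, $d=2$.** The variance is at least of order $\log n$ [NP, PP], with corresponding anti-concentration results in [Ch, DHHX, BC, E]. Newman and Piza [NP] obtained a power law in directions where the limit shape is curved.
* **Polymers with $d\ge2$ and FPP with $d\ge3$.** The variance was not known to diverge. For FPP the best lower bound was Kesten's constant [K]; see [ADH]. Nakajima [N] proved divergence of a different quantity, the non-random fluctuation.

The classical inequality of Wehr and Aizenman [WA] yields no positive exponent once there are two or more transverse dimensions. In physics it has been debated whether the KPZ fluctuation exponent vanishes above a finite upper critical dimension [LK] or decays like $1/d$ [C+]. Theorems 1 and 2 show that, for these models, it never vanishes and decays no faster than $1/d$. Our constant $c$ is very small, and we do not identify the true exponent.

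### Idea of the proof

As in [Ch], we construct a modified environment whose law is comparable to $\mathbb P$ and in which $h$ has moved by a large amount.

Improving one weight on the optimal (or Gibbs-sampled) path costs a constant factor in density. Making two improvements doubles the gain and squares this factor. On the other hand, making an improvement at one of $L$ randomly chosen times divides the factor by about $L$, provided the chosen time can be recognised afterwards.

The main point is that, on most scales, an improvement either can be recognised or is cheaper than its recorded cost (Lemma 6). This is because a point of the path has entropy $O(d\log n)$, which must be shared among order $\log n$ scales (Lemma 5). Thus $O(d)$ rounds of randomisation pay for one doubling, and we can make $2^{c(\log n)/d}$ improvements at bounded cost.

The use of the many possible times of a favourable event was suggested by work of Junk and Lacoin [J, JL1]. Telescoping entropy increments is familiar from [BDKY]. Lemmas 3 and 8 are standard and are proved for completeness.

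## 2. A common framework

Throughout, $n$ is large and $N=\lceil n^{1/3}\rceil$. Time intervals are intervals of integers. Both models come with a filtration $(\mathcal F_t)$ and a countable set $\Gamma$ of sequences $\gamma=(\gamma_0,\dots,\gamma_n)$ with $\gamma_0=0$.

**Polymer.** Let $\mathcal F_t$ be generated by the weights at times $\le t$, and let $\Gamma$ be the set of nearest-neighbour paths. Write
$$W_{s,t}(x,y)=E\Big[\prod_{k=s+1}^t\xi(k,S_k)\,1_{\{S_t=y\}}\,\Big|\,S_s=x\Big],\qquad W_t(y)=W_{0,t}(0,y),$$
where the walk is started from $x$ at time $s$. Define
$$\mu(\gamma|\omega)=\frac{\prod_{k\le n}\xi(k,\gamma_k)}{(2d)^nW_n},\quad 
\mu_t(\gamma|\omega)=\frac{\prod_{k\le t}\xi(k,\gamma_k)}{(2d)^tW_t(\gamma_t)},\quad 
b_{s,t}=\frac{W_s(\gamma_s)W_{s,t}(\gamma_s,\gamma_t)}{W_t(\gamma_t)} .$$

**FPP.** By symmetry assume $x\cdot e_1=n=|x|_\infty$. All estimates will be uniform in such $x$. Let $\mathcal F_t$ be generated by the edges inside the half-space $\{z\cdot e_1\le t\}$. Let $\Gamma$ consist of the sequences with $\gamma_t\cdot e_1=t$, and write $\omega(t,\gamma_t)$ for the weight of the edge $\{\gamma_t-e_1,\gamma_t\}$.

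The *trace* of a path from $0$ is the sequence of its first visits to the hyperplanes $\{z\cdot e_1=t\}$, $0\le t\le n$. Let $\mu(\gamma|\omega)$ be the indicator that there is a unique geodesic from $0$ to $x$ and that its trace is $\gamma$. Let $\mu_t(\gamma|\omega)$ be the indicator that there is a unique minimal path from $0$ to $\gamma_t$ within $\{z\cdot e_1\le t\}$ and that its trace is $\gamma_{\le t}$. Put $b_{s,t}=1$.

**Lemma 3.** In FPP the geodesic from $0$ to $x$ almost surely exists and is unique, and its expected number of edges is at most $C_0n$. For each $\eta>0$ there is $\eta'>0$ with the following property. If a weight falls outside a set $I$ with probability at most $\eta'$, then for large $n$ the geodesic has on average at most $\eta n$ edges with weight outside $I$.

*Proof.* Suppose a weight falls outside $I$ with probability at most $(4de)^{-1/\delta}$. The probability that some self-avoiding $k$-step path from $0$ has at least $\delta k$ weights outside $I$ is then at most $(2d)^k2^k(4de)^{-k}=e^{-k}$.

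Take $\delta=1/2$ and $I=[a_0,\infty)$ with $a_0>0$ small. By Borel–Cantelli, for all large $k$ every self-avoiding $k$-step path from $0$ weighs at least $a_0k/2$. So a geodesic exists, and it is unique because the weights are nonatomic. Its expected length is at most $2\mathbb ET(0,x)/a_0+\sum_kke^{-k}\le C_0n$.

For the last claim take $\delta=\eta/(2C_0)$. The expected number in question is at most $\delta C_0n+\sum_kke^{-k}$. ∎

In both models let
$$\mathbb Q(d\omega,\gamma)=\mathbb P(d\omega)\,\mu(\gamma|\omega).$$
We also write $\mathbb Q[\cdot]$ for expectation. Given $\omega$ and $\gamma_{\ge t}$, the conditional law of $\gamma_{\le t}$ is $\mu_t(\cdot|\omega)$, which is $\mathcal F_t$-measurable. The conditional probability of the value $\gamma_s$, for $s\le t$, is $b_{s,t}$. For the polymer this is the Markov property. For FPP it holds because an initial piece of the geodesic is a unique minimiser.

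For $s\le t$, let $p_{s,t}(\omega,\gamma)$ be a fixed version of $\mathbb Q(\gamma_s=z\,|\,\mathcal F_t)(\omega)$, evaluated at $z=\gamma_s$. If $\varphi\ge0$ depends only on $\mathcal F_t$ and $\gamma_{\le s}$, then
$$\mathbb Q[\varphi]=\sum_{\gamma_{\le s}}\mathbb E\big[p_{s,t}(\omega,\gamma)\,\mu_s(\gamma|\omega)\,\varphi(\omega,\gamma)\big].\tag{3}$$
In both models $\mathbb Q[|\gamma_t|_1]\le Cn$. Comparison with the distribution proportional to $e^{-|z|_1/n}$ therefore bounds the Shannon entropy, for large $n$:
$$H(\gamma_t)\le 2d\log n\qquad(0\le t\le n).\tag{4}$$

### Improvements

An *improvement of $\omega$ along $\gamma$ in a time interval* is an environment $\omega'$ that differs from $\omega$ only in the weights $\omega(t,\gamma_t)$ with $t$ in that interval. These weights may only be raised (polymer) or lowered (FPP). Define
$$\Delta_t(\omega')=\log\frac{\mu_t(\gamma|\omega')}{\mu_t(\gamma|\omega)},\qquad \Delta_\infty(\omega')=\log\frac{\mu(\gamma|\omega')}{\mu(\gamma|\omega)},$$
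with value $+\infty$ if the denominator vanishes.

In FPP, lowering weights on a unique minimiser keeps it the unique minimiser. So all these quantities are $0$, $\mathbb Q$-almost surely. For the polymer,
$$\Delta_t(\omega')=\beta\sum_{k\le t}(\omega'-\omega)(k,\gamma_k)-\log\frac{W_t(\gamma_t;\omega')}{W_t(\gamma_t;\omega)}\ \ge0,\tag{5}$$
and the same formula with the sum over $k\le n$ and with $W_n$ gives $\Delta_\infty$.

**Lemma 4.** Let $t<t'$, where $t'\le n$ or $t'=\infty$. Let $\omega''=\omega''(\omega,\gamma)$ be an improvement in $(t,n]$. In the polymer case, assume it depends on $\gamma$ only through $\gamma_{\ge t}$. Then there is $X=X(\omega,\gamma)\ge0$ with $\mathbb Q(X>y)\le e^{-y}$ such that, almost surely, for every improvement $\omega'$ in $(0,t]$,
$$\Delta_{t'}(\omega''')\ge\Delta_t(\omega')+\Delta_{t'}(\omega'')-X .$$
Here $\omega'''$ is the environment carrying both improvements.

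*Proof.* In FPP take $X=0$. For the polymer, condition on $(\omega,\gamma_{\ge t})$. Let $\psi(z)$ be the partition function in $\omega''$ from $(t,z)$ to $(t',\gamma_{t'})$, or to a free endpoint at time $n$ if $t'=\infty$. The conditioning fixes $\psi$.

Let $\nu$ and $\nu_*$ be the probability measures on $t$-step paths proportional to $\psi(S_t)\prod_{k\le t}\xi(k,S_k)$ and to $1_{\{S_t=\gamma_t\}}\prod_{k\le t}\xi(k,S_k)$, respectively. Then $\gamma_{\le t}$ has law $\nu_*$. The two measures have the same conditional law of $S_{\le k}$ given $S_k$, so
$$Z_k:=\frac{\nu(S_k=\gamma_k)}{\nu_*(S_k=\gamma_k)}=\frac{\nu(S_{\le k}=\gamma_{\le k})}{\nu_*(S_{\le k}=\gamma_{\le k})}.$$
This likelihood ratio is a nonnegative supermartingale with $Z_0=1$. By the maximal inequality, $X=\log\max_{0\le k\le t}Z_k$ has the required tail.

Suppose $\omega'$ multiplies $\xi(k,\gamma_k)$ by $1+w_k$, where $w_k\ge0$. Telescoping the product gives
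$$R(\nu):=\nu\Big[\prod_{k\le t}\big(1+w_k1_{\{S_k=\gamma_k\}}\big)\Big]=1+\sum_{k\le t}w_kr_k\,\nu(S_k=\gamma_k),$$
where $r_k$ is the conditional expectation, given $S_k=\gamma_k$, of the product of the factors before time $k$. The numbers $r_k$ are the same for $\nu$ and $\nu_*$. Hence $R(\nu)\le e^XR(\nu_*)$. Finally, by (5),
$$\Delta_{t'}(\omega''')-\Delta_t(\omega')-\Delta_{t'}(\omega'')=\log R(\nu_*)-\log R(\nu)\ge -X.\qquad∎$$

## 3. A statistic that is small on most scales

A *cell* is an interval $(u,u+4r]\subset(0,n]$. Put $u_k=u+kr$, and abbreviate $p_{u_i,u_k}$ to $p_{ik}$ and $b_{u_i,u_k}$ to $b_{ik}$. Define
$$V=\frac{p_{01}}{b_{01}}\cdot\frac{b_{23}b_{34}}{b_{24}},\qquad \Theta_{u,r}=\log\frac{p_{34}}{V},$$
with $|\Theta_{u,r}|=\infty$ if $p_{34}$ or $V$ vanishes. The essential property of $V$ is that
$$V(\omega',\gamma)=V(\omega,\gamma)\quad\text{for every improvement $\omega'$ in }(u_1,u_2].\tag{6}$$
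Indeed, for fixed $\gamma$, the factors $p_{01}$ and $b_{01}$ are $\mathcal F_{u_1}$-measurable. The ratio $b_{23}b_{34}/b_{24}$ equals $1$ in FPP. For the polymer it equals
$$\frac{W_{u_2,u_3}(\gamma_{u_2},\gamma_{u_3})\,W_{u_3,u_4}(\gamma_{u_3},\gamma_{u_4})}{W_{u_2,u_4}(\gamma_{u_2},\gamma_{u_4})},$$
which involves only weights after time $u_2$.

**Lemma 5.** Let $r_0,\dots,r_J$ be positive integers with $4r_j\le r_{j+1}\le N$ for $j<J$. For large $n$,
$$\sum_{j<J}\ \frac1n\sum_{u=0}^{n-N}\mathbb Q\big[|\Theta_{u,r_j}|\big]\le 10d\log n+7J .$$

*Proof.* For a discrete variable $Y$ and $\sigma$-fields $\mathcal A\subset\mathcal B$, let $\iota$ be the value at $y=Y$ of
$$\log\frac{\mathbb Q(Y=y|\mathcal B)}{\mathbb Q(Y=y|\mathcal A)}.$$
Then $\mathbb Q[e^{-\iota}]\le1$, so $\mathbb Q[|\iota|]\le\mathbb Q[\iota]+2$. We use three such variables.

* $\iota_1=\log(p_{04}/p_{01})$, with $Y=\gamma_{u_0}$, $\mathcal A=\mathcal F_{u_1}$ and $\mathcal B=\mathcal F_{u_4}$.
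* $\iota_2=\log(b_{01}/b_{03})$, with $Y=\gamma_{u_0}$, $\mathcal A=\sigma(\omega,\gamma_{u_3})$ and $\mathcal B=\mathcal A\vee\sigma(\gamma_{u_1})$.
* $\iota_3=\log(b_{23}b_{34}/b_{24})-\log(p_{34}b_{03}/p_{04})$, with $Y=\gamma_{u_3}$, $\mathcal A=\mathcal F_{u_4}\vee\sigma(\gamma_{u_0})$ and $\mathcal B=\mathcal A\vee\sigma(\gamma_{u_2},\gamma_{u_4})$.

Direct cancellation gives $\Theta_{u,r}=\iota_1+\iota_2-\iota_3$. Put
$$B(s,t)=-\mathbb Q[\log p_{s,t}]=H(\gamma_s|\mathcal F_t),\qquad B'(s,t)=-\mathbb Q[\log b_{s,t}]=H(\gamma_s|\omega,\gamma_{\ge t}).$$
By (4), both lie in $[0,2d\log n]$. As functions of $t$, $B$ is nonincreasing and $B'$ is nondecreasing. With the same abbreviations as before,
$$\mathbb Q[|\Theta_{u,r}|]\le6+(B_{01}+B_{34}-2B_{04})+(2B'_{03}+B'_{24}-B'_{01}-B'_{23}-B'_{34}).$$

Let $\bar B(r)=\frac1n\sum_{u=0}^{n-N}B(u,u+r)$, and define $\bar B'$ likewise. Shifting the range of summation by at most $N$ changes such an average by at most $2dN(\log n)/n=o(1)$. So for large $n$,
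$$\frac1n\sum_{u=0}^{n-N}\mathbb Q[|\Theta_{u,r}|]\le7+2\big(\bar B(r)-\bar B(4r)\big)+3\big(\bar B'(4r)-\bar B'(r)\big).$$
Sum over $r=r_0,\dots,r_{J-1}$. By monotonicity, the increments of each of $\bar B$ and $\bar B'$ add up to at most $2d\log n$. ∎

## 4. Schemes and their detection

A *scheme* on $(s,s+r]$ is a measurable rule that takes $(\omega,\gamma)$ and independent auxiliary randomness $\zeta$, and returns an improvement $\omega'$ along $\gamma$ in $(s,s+r]$ together with a real number $\rho$. We require two properties.

**(S1)** The new weights and $\rho$ depend only on $\zeta$, $\mathcal F_{s+r}$ and $\gamma_{\le s+r}$. In the polymer case they depend on $\gamma$ only through $\gamma_s,\dots,\gamma_{s+r}$.

**(S2)** For every fixed $\gamma\in\Gamma$ and every $\varphi\ge0$,
$$\mathbb E\big[e^{-\rho}\varphi(\omega')\big]\le\mathbb E[\varphi(\omega)].$$

Here and below, $\mathbb E$ integrates over $\omega\sim\mathbb P$ and $\zeta$ with $\gamma$ held fixed, while $\mathbb Q$ integrates over $(\omega,\gamma)\sim\mathbb Q$ and $\zeta$.

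When $s+2r\le n$, the *cost* of the scheme is the random variable
$$m=\rho-\Delta_{s+2r}(\omega').$$
It has the dependence described in (S1), with $s+2r$ in place of $s+r$. For the polymer this follows from (5).

**Lemma 6.** Let $A,K,L>0$, and consider a scheme on the second quarter $(u_1,u_2]$ of a cell. There is a set $E$ of pairs $(\omega,\gamma)$ with the following properties.

1. $E$ depends only on $\mathcal F_{u_4}$ and $\gamma_{\le u_4}$. In the polymer case it depends on $\gamma$ only through $\gamma_{u_0},\dots,\gamma_{u_4}$.
2. $\mathbb Q(E)\le\mathbb Q(|\Theta_{u,r}|>A)+Le^{2A-K}$.
3. For every $\gamma$ and every $\varphi\ge0$,
$$\mathbb E\big[e^{-\rho}\varphi(\omega');\ m>K,\ (\omega,\gamma)\notin E\big]\le\mathbb E\big[\big(1_E(\omega,\gamma)+L^{-1}\big)\varphi(\omega)\big].$$

*Proof.* Let
$$U=\{m>K,\ \ p_{34}(\omega',\gamma)\le e^{2A}p_{34}(\omega,\gamma)\}.$$
By (S2), the measure $\varphi\mapsto\mathbb E[e^{-\rho}\varphi(\omega');U]$ has a density $f(\cdot,\gamma)$ with respect to $\mathbb P$. The weights outside $\mathcal F_{u_4}$ are neither inspected nor changed, so we may take $f(\cdot,\gamma)$ to be $\mathcal F_{u_4}$-measurable. We may also take it to depend on $\gamma$ only through $\gamma_{\le u_3}$, and for the polymer only through $\gamma_{u_1},\dots,\gamma_{u_3}$.

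On $U$ we have $\mu_{u_3}(\gamma|\omega)>0$, since otherwise $m=-\infty$. Hence on $U$,
$$e^{-\rho}\mu_{u_3}(\gamma|\omega')=e^{-m}\mu_{u_3}(\gamma|\omega).$$
Using (3) twice,
$$\begin{aligned}\mathbb Q[f]&=\sum_{\gamma_{\le u_3}}\mathbb E\big[e^{-\rho}\,p_{34}(\omega',\gamma)\,\mu_{u_3}(\gamma|\omega');\,U\big]\\&\le e^{2A-K}\sum_{\gamma_{\le u_3}}\mathbb E\big[p_{34}(\omega,\gamma)\,\mu_{u_3}(\gamma|\omega)\big]=e^{2A-K}.\end{aligned}$$
Set $E=\{|\Theta_{u,r}|>A\}\cup\{f>1/L\}$. Property 1 is clear, and property 2 follows from Markov's inequality.

For property 3, split the left side according to whether $(\omega',\gamma)\in E$. By (S2), the part where it does is at most $\mathbb E[1_E\varphi]$. On the other part, $|\Theta_{u,r}|\le A$ at both $(\omega,\gamma)$ and $(\omega',\gamma)$, so (6) implies that $U$ occurs. That part is therefore at most $\mathbb E[f1_{E^c}\varphi]\le L^{-1}\mathbb E[\varphi]$. ∎

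## 5. Polynomially many improvements at bounded cost

Let $I,I'$ be disjoint compact intervals, each having positive probability under the law of one weight. Assume $I'$ lies to the right of $I$ for the polymer, and to the left of $I$ for FPP. Fix an integer $\ell\ge1$. To *upgrade block $s$* means to replace each weight $\omega(t,\gamma_t)$, $t\in(s,s+\ell]$, that lies in $I$ by a value in $I'$.

**Proposition 7.** Let $\varepsilon\in(0,1)$ and $\eta=\varepsilon/100$. There are $c_\varepsilon>0$, depending only on $\varepsilon$, and $M=M(d,\varepsilon)\ge1$ such that the following holds. Fix $I,I',\ell$ and $0<\kappa\le c_\varepsilon/d$, and let $n$ be large. Let $G_s$, $0\le s\le n-\ell$, be events depending on $(\omega,\gamma)$ with
$$\sum_s\mathbb Q(G_s^c)\le\eta n .\tag{7}$$
Then, after adding auxiliary randomness, there are an environment $\omega'$ and an event $\mathcal G$ with $\mathbb Q(\mathcal G)\ge1-90\eta$ such that:

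* **(a)** $\mathbb Q(\{\omega'\in\cdot\}\cap\mathcal G)\le M\,\mathbb P$.
* **(b)** $\omega'$ is obtained from $\omega$ by upgrading disjoint blocks, all inside one interval of length $N$.
* **(c)** On $\mathcal G$, at most $n^{7\kappa}$ blocks are upgraded, and $G_s$ occurs for at least $n^\kappa$ of the upgraded blocks $s$.

*Proof.* **Step 1: parameters.** Let $L=\lceil2e^{7/\eta}\rceil$ and put
$$A=\frac{100\,dL\log(4L)}{\eta},\qquad K=2A+\log\frac{L^2}\eta,\qquad r_j=(4L)^j\ell .$$
Let $J$ be the largest $j$ with $r_j\le N$. For large $n$ we have $\log n\le4J\log(4L)$. Put
$$\alpha=\frac{6\kappa\log n}J\le24\kappa\log(4L).$$
Since $K\le C_\varepsilon d$, we can choose $c_\varepsilon$ so that $\kappa\le c_\varepsilon/d$ implies $\alpha\le1/(2K)$.

**Step 2: the schemes.** We define a level-$j$ scheme on every interval of length $r_j$ in $(0,n]$.

At level $0$, upgrade the block, drawing the new weights independently from the weight distribution conditioned on $I'$. Let $q$ be the probability of $I'$. Each resulting weight has density at most $1/q$ with respect to its original law. So (S2) holds with $\rho=\rho_0:=\ell\log(1/q)$, and the cost is at most $\rho_0$.

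At level $j+1$, divide the interval into $L$ cells of length $4r_j$, numbered from left to right. The $k$-th *child* is the level-$j$ scheme on the second quarter of cell $k$. Run all the children on the same $(\omega,\gamma)$, with independent auxiliary randomness. Write $\rho^{(k)}$ and $m^{(k)}$ for the number returned by child $k$ and for its cost. Let $E_k$ be the set given by Lemma 6 for child $k$.

Independently, choose a uniform ordered pair $(i,i')$ of distinct children, and toss a coin with probability $\alpha$ of heads. There are three cases.

* *Doubling.* If the coin shows heads and $m^{(i)},m^{(i')}\le K$, apply the improvements of both $i$ and $i'$. Set $\rho=\rho^{(i)}+\rho^{(i')}+\log3$.
* *Saving.* If $m^{(i)}>K$ and $(\omega,\gamma)\notin E_1\cup\dots\cup E_i$, apply the improvement of $i$. Set $\rho=\rho^{(i)}+\log3-\log(L/2)$.
* *Otherwise*, apply the improvement of $i$. Set $\rho=\rho^{(i)}+\log3$.

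Property (S1) follows by induction and Lemma 6(1). To prove (S2), we show that each case contributes at most $\frac13\mathbb E[\varphi]$. For the third case this is (S2) for child $i$.

For doubling, fix $i,i'$ and drop the conditions defining the case. By (S1), the earlier child acts in the same way whether or not the later improvement has been applied. So the combined output is obtained by applying the later child and then applying the earlier child to the result. Two applications of (S2) give the bound.

For saving, note that the improvement of child $i$ does not affect membership in $E_1,\dots,E_{i-1}$. Apply Lemma 6(3) to $\varphi$ multiplied by the indicator of the complement of these sets. The contribution is at most
$$\frac L6\cdot\frac1L\sum_{i=1}^L\mathbb E\Big[\big(1_{E_i\setminus(E_1\cup\dots\cup E_{i-1})}+L^{-1}\big)\varphi\Big]\le\frac13\mathbb E[\varphi].$$

**Step 3: the cost is usually at most $K$.** Place a level-$J$ scheme at a starting point chosen uniformly in $\{0,\dots,n-2N\}$, independently of everything else. It is the root of an $L$-ary tree of schemes, all of whose costs are defined.

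Define a *marked line* as follows: $v_J$ is the root, and $v_j$ is the child $i$ chosen at $v_{j+1}$. This line is independent of $(\omega,\gamma)$ and of the coins. Let $m_j$ be the cost of $v_j$, and let $m_j'$ be the cost of the child $i'$ chosen at $v_{j+1}$. These two variables have the same law. Put $\pi_j=\mathbb Q(m_j>K)$.

Let $\theta_j$ be the probability that $(\omega,\gamma)$ lies in one of the sets $E_1,\dots,E_L$ used at $v_{j+1}$. The starting point of the $k$-th cell of $v_{j+1}$ lies in $[0,n-N]$, is independent of $(\omega,\gamma)$, and takes each value with probability at most $2/n$. Lemma 6(2), Markov's inequality and Lemma 5 give
$$\sum_{j<J}\theta_j\le\frac{2L}{A}(10d\log n+7J)+JL^2e^{2A-K}\le2\eta J.\tag{8}$$

The cost of a parent uses $\Delta$ at a later time than the costs of its children. To compare them, condition on all auxiliary randomness and use Lemma 4. For the single child $i$, apply it with $\omega''=\omega$. For the pair $i,i'$, apply it first to the later child with $\omega''=\omega$, and then to the earlier child with $\omega''$ equal to the later child's output. This last application is allowed by (S1).

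Let $X_j$ be the sum of the three resulting error variables, so that $\mathbb Q[X_j]\le3$. Then
$$m_{j+1}\le\log3+X_j+\begin{cases}2K&\text{if $v_{j+1}$ doubles},\\ m_j-\log(L/2)&\text{if $v_{j+1}$ saves},\\ m_j&\text{otherwise}.\end{cases}$$
When $v_{j+1}$ saves we have $m_j>K\ge\log(L/2)$. Saving has probability at least $\pi_j-\theta_j$, and doubling has probability at most $\alpha\le1/(2K)$. Taking positive parts and then expectations,
$$\mathbb Q[m_{j+1}^+]\le\mathbb Q[m_j^+]+6-(\pi_j-\theta_j)\log(L/2).$$
Sum over $j<J$. Using (8), $\log(L/2)\ge7/\eta$, and $\rho_0\le J$ for large $n$, we get
$$\sum_{j<J}\pi_j\le\frac{\rho_0+6J}{\log(L/2)}+2\eta J\le3\eta J .\tag{9}$$
Choose a deterministic $j_*\in[J/2,J)$ with $\pi_{j_*}\le7\eta$. Let $(\omega',\rho)$ be the output of $v_{j_*}$. Then (b) holds.

**Step 4: the density bound.** Put $M=e^K/\eta$ and
$$\mathcal G_1=\{\rho-\Delta_\infty(\omega')\le\log M\}.$$
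Lemma 4 with $t'=\infty$ and $\omega''=\omega$ gives $\mathbb Q(\mathcal G_1^c)\le7\eta+\eta$. The position of $v_{j_*}$ is independent of $(\omega,\gamma)$ and of the randomness used inside $v_{j_*}$, so its output satisfies (S2). Therefore
$$\begin{aligned}\mathbb Q[\varphi(\omega');\mathcal G_1]&=\sum_\gamma\mathbb E\big[\mu(\gamma|\omega)\varphi(\omega');\mathcal G_1\big]\\&\le M\sum_\gamma\mathbb E\big[e^{-\rho}\mu(\gamma|\omega')\varphi(\omega')\big]\le M\,\mathbb E[\varphi].\end{aligned}$$
Thus (a) holds for every event $\mathcal G\subset\mathcal G_1$.

**Step 5: counting blocks.** Let $\mathcal T$ be the tree of schemes actually used by $v_{j_*}$. It has two children at each doubling and one child at every other internal vertex. Its leaves are the upgraded blocks.

The tree $\mathcal T$ is contained in the tree obtained by doubling at every head. So its expected number of leaves is at most $(1+\alpha)^J\le n^{6\kappa}$, and it has at most $n^{7\kappa}$ leaves with probability $1-o(1)$.

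For a leaf $w$ of $\mathcal T$, let $D(w)$ be the number of doublings above $w$ in $\mathcal T$. The marked vertex $v_0$ is always a leaf of $\mathcal T$. The number of heads at $v_1,\dots,v_{j_*}$ is binomial with mean at least $\alpha J/2\to\infty$. It is therefore at least $\alpha J/3$ with probability $1-o(1)$.

The coin at $v_{j+1}$ is independent of $(m_j,m'_j)$. By (9), the expected number of these heads that fail to produce a doubling is at most $2\alpha\sum_j\pi_j\le6\eta\alpha J$. Markov's inequality at level $\alpha J/12$ gives
$$\mathbb Q\big(D(v_0)<\alpha J/4\big)\le72\eta+o(1).$$

Call a leaf *good* if its block $s$ satisfies $G_s$. The position of $v_0$ is independent of $(\omega,\gamma)$ and takes each value with probability at most $2/n$. By (7), $v_0$ is good with probability at least $1-2\eta$.

Exchanging $i$ and $i'$ at a doubling vertex of $\mathcal T$ preserves the law of the auxiliary randomness and changes neither $\mathcal T$ nor any output. Hence, given $(\omega,\gamma,\mathcal T)$, the marked line makes an independent fair choice at each doubling. In particular, $v_0=w$ with conditional probability $2^{-D(w)}$. It follows that
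$$\mathbb Q\big(v_0\text{ good},\ D(v_0)\ge\alpha J/4,\ \mathcal T\text{ has fewer than }n^\kappa\text{ good leaves}\big)\le n^\kappa2^{-\alpha J/4}.$$
The right side equals $n^{\kappa(1-\frac32\log2)}$, which tends to $0$.

Let $\mathcal G$ be the intersection of $\mathcal G_1$ with the two counting events in (c). Then $\mathbb Q(\mathcal G^c)\le(8+72+2)\eta+o(1)\le90\eta$. ∎

## 6. Localisation in strong disorder

This section concerns only the polymer. Proposition 7 holds at every temperature. We use $F<0$ to show that the upgrades raise $\log W_n$ substantially.

The first lemma is the standard rate-of-convergence bound; compare [CV, LW].

**Lemma 8.** There is $C<\infty$ such that for all $k\ge2$,
$$kF-C\sqrt{k\log k}\le\mathbb E\log W_k\le kF,\qquad \mathbb E\log W_{2k}(0)\ge2kF-2C\sqrt{k\log k}.$$

*Proof.* By the Markov property and Jensen's inequality, $\mathbb E\log W_k$ is superadditive. This gives the upper bound.

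Fix a point $x$ reachable in $k$ steps. Let $e^{U_t}$ be the ratio of $W_k(x)$ to the same partition function with $\xi(t,\cdot)$ replaced by $1$. This ratio is a convex combination of the variables $\xi(t,\cdot)$, with coefficients independent of them. So
$$\mathbb E[e^{U_t}|\mathcal F_{t-1}]=1,\qquad \mathbb E[e^{-U_t}|\mathcal F_{t-1}]\le C_1:=\mathbb E\xi^{-1},$$
and $\mathbb E[U_t|\mathcal F_{t-1}]\in[-\log C_1,0]$.

The martingale increments of $\log W_k(x)$ are $D_t=\mathbb E[U_t|\mathcal F_t]-\mathbb E[U_t|\mathcal F_{t-1}]$. They satisfy $\mathbb E[e^{|D_t|}|\mathcal F_{t-1}]\le2C_1$, and hence $\mathbb E[e^{\theta D_t}|\mathcal F_{t-1}]\le e^{2C_1\theta^2}$ for $0<\theta\le1$.

Subadditivity of $y\mapsto y^\theta$ gives $\mathbb EW_{jk}^\theta\le\big(\sum_x\mathbb EW_k(x)^\theta\big)^j$. Applying Jensen's inequality and letting $j\to\infty$,
$$\theta kF\le\log\sum_x\mathbb EW_k(x)^\theta\le d\log(2k+1)+2C_1\theta^2k+\theta\max_x\mathbb E\log W_k(x).$$
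With $\theta=\sqrt{(\log k)/k}$, we obtain an $x$ such that $\mathbb E\log W_k(x)\ge kF-C\sqrt{k\log k}$. Both lower bounds follow, using $W_k\ge W_k(x)$, $W_{2k}(0)\ge W_k(x)W_{k,2k}(x,0)$ and lattice symmetry. ∎

Define *grid times* $t_i=\min(iN,n)$. For $t\in(t_{i-1},t_i]$, let $q_t(\omega,\gamma)$ be the polymer probability of $\{S_t=\gamma_t\}$, conditioned on $S$ agreeing with $\gamma$ at times $t_{i-1}$ and $t_i$. By the Markov property, conditioning on further grid times does not change $q_t$.

**Lemma 9.** Suppose $F<0$. For every $\eta>0$ there is $\delta>0$ such that $\sum_{t=1}^n\mathbb Q(q_t<\delta)\le\eta n$ for all large $n$.

*Proof.* Let $r$ be a large even integer. In an independent environment put $Y(x)=W_{0,r}(x,x)$, and let $y=\mathbb EY(0)=P(S_r=0)$. For a finitely supported probability measure $\nu$ on $\mathbb Z^d$, define
$$\Psi(\nu)=\mathbb E\log\sum_x\nu(x)Y(x).$$
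Jensen's inequality and Lemma 8 give $\Psi(\nu)\ge rF-2C\sqrt{r\log r}$.

Call $\nu$ *spread* if its atoms of size less than $\delta$ have total mass at least $\eta$. In that case let $\nu'$ be $\nu$ conditioned on these atoms, and put $\bar Y=\sum_x\nu'(x)Y(x)$. The field $Y$ has finite range of dependence and $\max\nu'\le\delta/\eta$, so $\operatorname{Var}\bar Y\le C_r\delta/\eta$. By convexity, $\mathbb E\bar Y^{-2}\le\mathbb EY(0)^{-2}<\infty$. Hence
$$\mathbb E\log\frac y{\bar Y}\le\mathbb E\,\frac{y-\bar Y}{\bar Y}\le\big(\operatorname{Var}\bar Y\cdot\mathbb EY(0)^{-2}\big)^{1/2}\le1$$
if $\delta=\delta(r,\eta)$ is small enough.

Since $y$ decays only polynomially in $r$, for large $r$ every spread $\nu$ satisfies $\Psi(\nu)\ge\log(\eta y)-1\ge rF/2$. Thus, for all $\nu$,
$$\Psi(\nu)\ge rF-2C\sqrt{r\log r}+\tfrac12r|F|\,1_{\{\nu\text{ spread}\}}.\tag{10}$$

Let $k=\lceil n/N\rceil$. For $1\le i\le k$, choose $s_i\in(t_{i-1},t_i]$ maximising $\mathbb Q(q_{s_i}<\delta)$. Let $\nu_i$ be the conditional law of $\gamma_{s_i}$ given $\omega$ and the positions at the grid times.

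Insert an independent slab of $r$ layers into the environment after each time $s_i$. The result is an i.i.d. environment of length $n+kr$. Keep only the paths that leave each slab at the point where they entered it. This shows that the new partition function is at least
$$W_n\sum_\gamma\mu(\gamma|\omega)\prod_{i=1}^kY_i(\gamma_{s_i}),$$
where the $Y_i$ are independent copies of $Y$, independent of $\omega$.

Given $\omega$ and the grid positions, the variables $\gamma_{s_i}$ are independent with laws $\nu_i$. Take logarithms, apply Jensen's inequality to the average over grid positions, and take expectations. With Lemma 8 this gives
$$\sum_{i=1}^k\mathbb Q[\Psi(\nu_i)]\le\mathbb E\log W_{n+kr}-\mathbb E\log W_n\le krF+C\sqrt{n\log n}.$$
Combining this with (10),
$$\frac1k\sum_{i=1}^k\mathbb Q(\nu_i\text{ spread})\le\frac{2}{r|F|}\Big(2C\sqrt{r\log r}+\frac{C\sqrt{n\log n}}k\Big).$$
As $k\sim n^{2/3}$, the right side is at most $\eta$ if first $r$ and then $n$ is taken large.

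Finally, $\mathbb Q(q_{s_i}<\delta)\le\eta+\mathbb Q(\nu_i\text{ spread})$. By the choice of the $s_i$, we get $\sum_t\mathbb Q(q_t<\delta)\le2\eta kN\le4\eta n$. Replacing $\eta$ by $\eta/4$ finishes the proof. ∎

## 7. Proof of Theorems 1 and 2

Let $h=\log W_n$ for the polymer and $h=-T(0,x)$ for FPP. The sign does not affect (1) or (2). Fix $\varepsilon\in(0,1)$, take $\eta$, $c_\varepsilon$ and $M$ from Proposition 7, and put $\kappa_0=c_\varepsilon/d$.

**Claim.** For each fixed $\kappa\in(0,\kappa_0]$ and all large $n$, there are an environment $\omega'$ and an event $\mathcal G'$ with $\mathbb Q(\mathcal G')\ge1-\varepsilon$ such that $\mathbb Q(\{\omega'\in\cdot\}\cap\mathcal G')\le M\mathbb P$ and
$$2n^{\kappa/2}<h(\omega')-h(\omega)\le n^{8\kappa}\qquad\text{on }\mathcal G'.\tag{11}$$

In both cases below, $g_->0$ and $g_+<\infty$ denote the smallest and largest distance between a point of $I$ and a point of $I'$.

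*Proof for FPP.* Since the weights are nonatomic, we can choose a compact interval $I$ of probability at least $1-\eta'$, with $\eta'$ from Lemma 3, and a compact interval $I'$ of positive probability strictly to its left. Take $\ell=1$ and $G_s=\{\omega(s+1,\gamma_{s+1})\in I\}$. The edges involved are distinct edges of the geodesic, so Lemma 3 gives (7).

Apply Proposition 7. The geodesic is the same in $\omega$ and $\omega'$, so on $\mathcal G$,
$$g_-n^\kappa\le h(\omega')-h(\omega)\le g_+n^{7\kappa}.$$
This gives (11) with $\mathcal G'=\mathcal G$.

*Proof for the polymer.* Choose any admissible $I,I'$. They exist because the weights are non-constant.

Under $\mathbb Q$, condition on $\gamma$ and on all weights other than $\omega(t,\gamma_t)$. This weight then has a density, relative to its original law, proportional to $\phi(\xi)=\xi/(a_1+a_2\xi)$ for some $a_1\ge0$ and $a_2>0$. We have $\phi(\xi)\ge\min(1,\xi)\phi(1)$, and $\mathbb E\phi(\xi)\le\phi(1)$ by concavity. So the conditional probability that this weight lies in $I$ is at least
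$$p_0:=\mathbb E\big[\min(1,\xi(1,0));\ \omega(1,0)\in I\big]>0.$$

Choose $\ell$ with $(1-p_0)^\ell\le\eta/2$. Take $\delta$ from Lemma 9, applied with $\eta/(2\ell)$. Let $G_s$ be the event that some $t\in(s,s+\ell]$ has both $\omega(t,\gamma_t)\in I$ and $q_t\ge\delta$. Then
$$\sum_s\mathbb Q(G_s^c)\le n(1-p_0)^\ell+\ell\sum_t\mathbb Q(q_t<\delta)\le\eta n,$$
so Proposition 7 applies.

Let $\Lambda_i$ be the set of paths that agree with $\gamma$ at times $t_i,t_{i+1},t_{i+2}$. For each $i$ there are at most $(2n+1)^{3d}$ possible such sets. So with $\mathbb Q$-probability $1-O(1/n)$,
$$\mu(\Lambda_i|\omega)\ge n^{-3d-2}\quad\text{for all }i.$$
Let $\mathcal G'$ be the intersection of this event with $\mathcal G$.

By Proposition 7(b), all upgrades lie in $(t_i,t_{i+2}]$ for some $i$. Restricting to $\Lambda_i$ and applying Jensen's inequality,
$$\frac{W_n(\omega')}{W_n(\omega)}\ge\mu(\Lambda_i|\omega)\exp\Big(\beta\sum_t(\omega'-\omega)(t,\gamma_t)\,q_t\Big).$$
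Thus on $\mathcal G'$,
$$\beta g_-\delta\,n^\kappa-(3d+2)\log n\le h(\omega')-h(\omega)\le\beta g_+\ell\,n^{7\kappa}.$$
This gives (11) and proves the Claim.

**Conclusion.** Let $a\in\mathbb R$ and $0\le u\le n^{\kappa/2}$. If $|h(\omega)-a|\le u$ and $\mathcal G'$ occurs, then $h(\omega')-a\in(n^{\kappa/2},2n^{8\kappa}]$. Since $\omega$ has law $\mathbb P$ under $\mathbb Q$, the Claim gives
$$\mathbb P(|h-a|\le u)\le\varepsilon+M\,\mathbb P\big(h-a\in(n^{\kappa/2},2n^{8\kappa}]\big).\tag{12}$$

For (1), take $\varepsilon=1/4$, $\kappa=\kappa_0$ and $u=n^{\kappa_0/2}$. Then (12) yields, for every $a$,
$$\mathbb P\big(|h-a|>n^{\kappa_0/2}\big)\ge\frac{3}{4(M+1)}=:p(d).$$
Taking $a=\mathbb Eh$ gives $\operatorname{Var}h\ge p(d)n^{\kappa_0}\ge n^{\kappa_0/2}$ for large $n$. This is (1) with $c=c_{1/4}/2$.

For (2), let $k=\lceil M/\varepsilon\rceil$ and $\kappa_i=20^{-i}\kappa_0$ for $0\le i<k$. For large $n$ the $k$ intervals $(n^{\kappa_i/2},2n^{8\kappa_i}]$ are disjoint. Average (12) over $\kappa=\kappa_0,\dots,\kappa_{k-1}$, with $u=n^{\kappa_{k-1}/2}$. This gives
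$$\sup_a\mathbb P\big(|h-a|\le n^{\kappa_{k-1}/2}\big)\le\varepsilon+M/k\le2\varepsilon .$$
The exponent depends only on $d$ and $\varepsilon$. Replacing $\varepsilon$ by $\varepsilon/2$ proves (2). ∎
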